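\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}

\title{Maximum cuts of sparse random graphs form a single cluster}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\whp}{w.h.p.\ }
\newcommand{\E}{\mathbb E}
\newcommand{\G}{\mathbb G}
\newcommand{\F}{\mathcal F}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\one}{\mathbf 1}
\newcommand{\ent}{\mathsf H}
\newcommand{\dist}{\mathrm{Dist}_{\mathrm{BP}}}
\newcommand{\MC}{\mathrm{MAXCUT}}
\newcommand{\TV}{d_{\mathrm{TV}}}
\DeclareMathOperator{\cut}{cut}
\DeclareMathOperator{\un}{un}
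\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\loss}{loss}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Po}{Po}
\DeclareMathOperator{\KL}{KL}
\DeclareMathOperator{\St}{St}

\begin{document}
\maketitle

\begin{abstract}
We use the recently proved M\'ezard--Parisi formula to study the geometry of the largest cuts of $G\sim G(n,\frac cn)$, for every fixed $c$. We show that \whp any two cuts of size $\MC(G)-o(n)$ can be transformed into one another by moving one vertex at a time, while losing only $o(n)$ edges. In particular, MAXCUT has no overlap gap at any average degree. The proof has two parts. First, every nearly maximum cut is connected in this way to a cut that a local rule produces with probability $e^{-o(n)}$. Second, all such outputs of a local rule with similar local statistics lie in one cluster, however large the radius of the rule.
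\end{abstract}

\section{Introduction}

We write a bipartition of a graph $G=(V,E)$ as a vector of \emph{spins} $\sigma\in\{\pm1\}^V$. Let $\cut_G(\sigma)$ be the number of edges whose ends have different spins, and let $\un_G(\sigma)=|E|-\cut_G(\sigma)$. The maximum of $\cut_G$ is $\MC(G)$. The minimum of $\un_G$ is the \emph{distance from bipartiteness}, $\dist(G)$.

For $G\sim G(n,\frac cn)$ the optimal value is by now well understood. Coppersmith, Gamarnik, Hajiaghayi and Sorkin \cite{CGHS} showed that $\dist(G)$ becomes linear in $n$ as $c$ passes $1$. Gishboliner, Krivelevich and Kronenberg \cite{GKK} proved that it is $\Theta(\varepsilon^3)n$ for $c=1+\varepsilon$. Bayati, Gamarnik and Tetali \cite{BGT} proved that $\MC(G)/n$ converges, and Dembo, Montanari and Sen \cite{DMS} found the behavior of the limit as $c\to\infty$. Very recently, OpenAI \cite{OAI} and Panchenko \cite{Pan} independently proved the variational formula of M\'ezard and Parisi \cite{MP}, which determines the limit for every $c$.

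Much less is known about the optimal cuts themselves. For many problems on sparse random graphs of large average degree, the good solutions break into clusters that are far apart. This happens for colorings \cite{AC}, for independent sets \cite{CE,GS}, and for the analogue of MAXCUT in $k$-uniform hypergraphs with even $k\ge4$ \cite{CGPR}. In the last two cases there is an \emph{overlap gap}: a whole interval of distances never occurs between two nearly optimal solutions. This is a standard obstruction to algorithms (see \cite{Gam}).

MAXCUT in graphs has been expected to behave differently. The evidence comes from its limit as $c\to\infty$, the Sherrington--Kirkpatrick model. The overlap distribution of that model was recently shown to have no gap \cite{Lop,Chen,OAI2}, which confirms the hypothesis behind the algorithms of \cite{Mon,EMS}. However, comparison with that model incurs an error of $o_c(\sqrt c)n$ edges, so it says nothing about cuts within $o(n)$ of the maximum at a fixed $c$. Moreover, a set can realize all distances and still be far from connected.

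We prove connectivity at every fixed $c$. The \emph{barrier} between two bipartitions is
\[
\beta_G(\sigma,\sigma')=\min\ \max_i\ \un_G(\sigma^i),
\]
where the minimum is over all sequences $\sigma=\sigma^0,\sigma^1,\dots,\sigma^m=\sigma'$ in which consecutive terms differ at one vertex.

\begin{theorem}\label{thm:main}
For all $c,\varepsilon>0$ there is $\kappa>0$ such that \whp $G\sim G(n,\frac cn)$ has the following property. Any two bipartitions with $\un_G(\sigma),\un_G(\sigma')\le\dist(G)+\kappa n$ satisfy
\[
\beta_G(\sigma,\sigma')\le\dist(G)+\varepsilon n .
\]
\end{theorem}

The theorem covers all nearly maximum cuts, including the exact maximizers. Taking $\sigma'=-\sigma$ rules out an overlap gap, as seen from any one of them.

\begin{corollary}
For all $c,\varepsilon>0$ there is $\kappa>0$ such that the following holds \whp For every $\sigma$ with $\cut_G(\sigma)\ge\MC(G)-\kappa n$ and every $0\le k\le n$, some bipartition at Hamming distance exactly $k$ from $\sigma$ cuts at least $\MC(G)-\varepsilon n$ edges.
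\end{corollary}

To our knowledge, neither statement was known for any fixed $c>1$. Theorem \ref{thm:main} follows from two results about local rules, which we state in the Poisson model. Let $\G(n,c)$ be the multigraph on $[n]$ with $\Po(cn/2)$ edges whose ends are independent and uniform. The half-edges at each vertex are numbered in a random order.

A \emph{labeling} is a vector $\xi\in\Xi^n$, where $\Xi$ is a finite set. The \emph{$r$-view} of a vertex is the tree of non-backtracking walks of length at most $r$ from it, with its labels and half-edge numbers. We write $\St_r(\xi)$ for the empirical distribution of the $r$-views. A \emph{local rule of radius $r$} is a map $\tau$ from $r$-views to spins. It turns a labeling $\xi$ into a bipartition $\tau(\xi)$.

\begin{theorem}\label{thm:rule}
For all $c,\varepsilon,\gamma>0$ there are $\theta\in(0,\varepsilon)$ and $r$ such that for every $D$ there are $\kappa>0$, a finite set $\Xi$, a local rule $\tau$ of radius $r$ and a distribution $\nu$ with the following property. Let $n$ be large, let $G\sim\G(n,c)$, and obtain $G'$ by deleting each edge with probability $\theta$. With probability at least $\frac12$, for every $\sigma$ with $\un_G(\sigma)\le\dist(G)+\kappa n$, at least an $e^{-\gamma n}$ fraction of the labelings $\xi$ of $G'$ satisfy
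\[
\beta_{G'}(\sigma,\tau(\xi))\le\un_{G'}(\sigma)+\varepsilon n
\qquad\text{and}\qquad \TV(\St_D(\xi),\nu)\le\gamma .
\]
\end{theorem}

\begin{theorem}\label{thm:cluster}
For all $c,\varepsilon>0$ there is $\gamma>0$ such that for all $r$ and $0<c'\le c$ there is $D$ with the following property. Fix a finite set $\Xi$ and a local rule $\tau$ of radius $r$, and let $G\sim\G(n,c')$. Then \whp one can discard an $e^{-2\gamma n}$ fraction of the labelings so that any two remaining ones with $\TV(\St_D(\xi),\St_D(\xi'))\le2\gamma$ satisfy
\[
\beta_G(\tau(\xi),\tau(\xi'))\le\un_G(\tau(\xi))+\varepsilon n .
\]
\end{theorem}

The essential point in Theorem \ref{thm:cluster} is that $\gamma$ does not depend on $r$.

The only deep result that we quote is the M\'ezard--Parisi formula (Theorem \ref{thm:MP}). What singles out MAXCUT is Lemma \ref{lem:even}: a vertex of Poisson degree splits into two identically distributed halves, and as a result the M\'ezard--Parisi functional has a nonpositive \emph{fourth} derivative along segments of symmetric laws. This is an instance of reflection positivity \cite{FILS}, and it takes the place of the differential inequalities used in \cite{Lop,Chen}. In Section \ref{sec:tree} we deduce that on a tree, the optimizer of the formula is determined by its values on an arbitrarily sparse set. This is a form of endogeny in the sense of \cite{AB}, and it supplies the local rule.

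\subsection{Notation and terminology}

An event holds \emph{with high probability} (w.h.p.) if its probability tends to $1$ as $n\to\infty$. The degree $c$ is fixed, and all implied constants may depend on it. We write $t_\pm=\max(\pm t,0)$ and $\osc X=\sup X-\inf X$. Entropy, mutual information and relative entropy are denoted by $\ent$, $I$ and $\KL$. We abbreviate positive semidefinite to PSD, and $\|\cdot\|_2$ is the Hilbert--Schmidt norm. Level and depth parameters are always fixed before $n\to\infty$.

\section{Tools}

\subsection{Nested expectations}

Fix a finite set of positive numbers, called \emph{levels}. Except in Theorem \ref{thm:MP}, the levels are $\delta,2\delta,\dots,1/\delta$, where $1/\delta$ is a large integer. \emph{Coins} are independent uniform variables in $[0,1]$, each assigned to a level. Let $\F_y$ be generated by the coins of level at most $y$. For a bounded function $X$ of finitely many coins, put $X_y=X$ at the top level and
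\begin{equation}\label{eq:rec}
X_{y^-}=\frac1y\log\E\big[e^{yX_y}\mid\F_{y^-}\big],
\end{equation}
where $y^-$ is the level preceding $y$, or $0$ if there is none. The \emph{value} of $X$ is $\val(X)=X_0$. The \emph{tilt} $Q^X$ is the law of the coins with density $\prod_y e^{y(X_y-X_{y^-})}$. All other randomness, such as the choice of a graph, is held fixed in these definitions.

\begin{lemma}\label{lem:val}
Let $y$ be a level.
\begin{enumerate}[label=(\alph*)]
\item The map $X\mapsto X_y$ is monotone and convex, and commutes with adding $\F_y$-measurable functions. If $X,X'$ use disjoint coins, then $(X+X')_y=X_y+X'_y$ and $Q^{X+X'}=Q^X\otimes Q^{X'}$.
\item The differences $W_y=(X+Z)_y-X_y$ obey \eqref{eq:rec} with expectations taken under $Q=Q^X$. Hence
\[
\E_QW_y\le W_0\le\tfrac1y\log\E_Qe^{yW_y}\le\E_QW_y+y(\osc W_y)^2 .
\]
On $\F_y$, the density of $Q^{X+Z}$ with respect to $Q^X$ is $\exp\big(\delta\sum_{0\le z<y}(W_y-W_z)\big)$, which lies between $e^{-y\osc Z}$ and $e^{y\osc Z}$.
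\item $\exp\big(y(\max_iX^i)_y\big)\le\sum_i\exp(yX^i_y)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Item (a) and the recursion in (b) follow by downward induction. The inequalities in (b) are those of Jensen and Hoeffding, and the density is found by summation by parts. For (c), note that $e^{yX_{z-\delta}}$ is the conditional $L^{z/y}$ norm of $e^{yX_z}$ for $z>y$, and apply Minkowski's inequality.
\end{proof}

\subsection{Gadgets}

A \emph{system} is a bounded function $H$ of the coins and of spins at finitely many sites. We write $H_y$, $\val(H)$ and $Q^H$ for the objects associated with $\max_\sigma H$. A \emph{gadget} $x$ is a system with one site. Different gadgets always use disjoint coins. Let $\bar x(s)=x(-s)$, and let $x|_y$ be the gadget obtained by fixing the values of all coins of level at most $y$. To \emph{attach} $x$ to a site $v$ is to join the two sites by an edge. This amounts to adding $\hat x(\sigma_v)$, where
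\[
\hat x(s)=\max_t\big(x(t)+\one[s\ne t]\big)=\max x+1-(sh)_+
\]
and $h$ is $x(+)-x(-)$ truncated to $[-1,1]$.

Put $M_{1/\delta}=h$, and let $M_{y-\delta}$ be the conditional law of $M_y$ given $\F_{y-\delta}$ under $Q^x$. The \emph{type} of $x$ is $M_0$. Types form a compact metric space. By sampling the chain $(M_y)$ with one coin per level, every type is realized by a \emph{reduced} gadget, meaning one with $\max x=0$ and $x\ge-1$. Lemma \ref{lem:val}(b) and downward induction give the following.

\begin{observation}\label{obs:type}
Let $H$ be obtained by attaching gadgets $x_1,\dots,x_k$ to a system. Then $H_y-\sum_i(x_i)_y$ depends on $x_i$ only through the type of $x_i|_y$, and continuously so. If $H=\sum_i\hat x_i$, the same holds for the type of $H|_y$. The $Q^x$-law of the sequence of types of the $x|_y$ is determined by the type of $x$.
\end{observation}

Thus an attached gadget may be replaced by any other gadget of the same type.

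\begin{lemma}\label{lem:psd}
For every system $H$ and every $J>0$, the following kernel on pairs of sites is PSD:
\[
K_J(u,v)=J+\val(H)-\val\big(H+J\one[\sigma_u\ne\sigma_v]\big).
\]
\end{lemma}

\begin{proof}
Let $k_y(u,v)=J+H_y-(H+J\one[\sigma_u\ne\sigma_v])_y$. At the top level, and for $0\le t<J$, we have $k_y(u,v)>t$ exactly when $\sigma_u=\sigma_v$ for all $\sigma$ with $H(\sigma)\ge\max H-t$. This is an equivalence relation, so $1-e^{-yk_y}=\int_0^Jye^{-yt}\one[k_y>t]\,dt$ is PSD.

Suppose that $1-e^{-yk_y}$ is PSD at some level $y$. By Lemma \ref{lem:val}(b), $m=1-e^{-yk_{y-\delta}}$ is its conditional expectation under $Q^H$, so $m$ is PSD. The functions $1-(1-m)^{(y-\delta)/y}$ and $-\log(1-m)$ have nonnegative Taylor coefficients. By Schur's product theorem, the first continues the induction and the second completes it.
\end{proof}

For gadgets $x,x'$, define $K_J(x,x')$ using the system $x(s)+x'(s')$. This kernel is PSD too: apply the lemma to $N$ independent copies of each gadget and let $N\to\infty$. We put $K=K_1$. It is a continuous function of the two types, so
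\[
K(x,x')=\langle\psi(x),\psi(x')\rangle
\]
for a continuous map $\psi$ into the unit ball of a Hilbert space. Let $\mathcal D$ be the closed span of the differences $\psi(x)-\psi(x')$.

\begin{lemma}\label{lem:op}
For every gadget $a$ there is a self-adjoint operator $O_a$ on $\mathcal D$, of norm at most $1$, such that $\psi(a+\hat x)-\psi(a+\hat x')=O_a(\psi(x)-\psi(x'))$.
\end{lemma}

\begin{proof}
The quantity $\val(a+\hat x+\hat w)=\val(a+\hat x)+\val(w)+1-K(a+\hat x,w)$ is symmetric in $x$ and $w$. Taking differences in both variables shows that $O_a$ is well defined and symmetric on finite linear combinations $f$ of differences. For such $f$, the sequence $\|O_a^kf\|$ is bounded, because $\|\psi\|\le1$. It is log-convex by the Cauchy--Schwarz inequality, and is therefore nonincreasing.
\end{proof}

\subsection{The M\'ezard--Parisi formula}

A \emph{law} $\rho$ is a probability measure on types. It is \emph{symmetric} if it is invariant under $x\mapsto\bar x$. Inside norms and inner products, $\rho$ stands for $\int\psi\,d\rho$. A \emph{$\rho$-star} is a gadget $a=\sum_{i\le N}\hat x_i$, where $N\sim\Po(c)$ and the $x_i$ are independent reduced gadgets of law $\rho$. Let $T\rho$ be the law of $a$, and put
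\[
V(\rho)=\E\val(a),\qquad \cP(\rho)=V(\rho)-\frac c2\big(1-\|\rho\|^2\big).
\]
The maps $T$ and $\cP$ are continuous. Replacing the $x_i$ one at a time and using Lemma \ref{lem:op} gives
\begin{equation}\label{eq:lip}
\|T\rho-T\rho'\|\le c\|\rho-\rho'\| .
\end{equation}

We quote the main theorem of \cite{OAI} for the interaction $e^{t\one[s\ne s']}\propto1-\tanh(t/2)ss'$, which satisfies its hypotheses. We only need the inequality ``$\ge$'', which is also contained in \cite[Theorem 2.1]{Pan}.

\begin{theorem}[\cite{OAI,Pan}]\label{thm:MP}
Let $t>0$ and $G\sim\G(n,c)$. Then $\lim_n\frac1{tn}\E\log\sum_\sigma e^{t\cut_G(\sigma)}$ is the infimum of
\[
\E\val\Big(\frac1t\log\sum_s\prod_{i\le N}\sum_{s'}p_i(s')e^{t\one[s\ne s']}\Big)
-\frac c2\,\E\val\Big(\frac1t\log\sum_{s,s'}p_1(s)p_2(s')e^{t\one[s\ne s']}\Big),
\]
where $N\sim\Po(c)$. The infimum is over finite sets of levels in $(0,t)$ and over i.i.d.\ random functions $p_i$, each mapping its own coins to a probability vector on $\{\pm1\}$.
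\end{theorem}

\begin{corollary}\label{cor:MP}
$\limsup_{\delta\to0}\min_\rho\cP(\rho)\le\liminf_n\frac1n\E\,\MC(\G(n,c))$.
\end{corollary}

\begin{proof}
Take $x_i(s)=\max\{-1,\frac1t\log(p_i(s)/\max p_i)\}$. Replacing sums over spins by maxima changes both sides of Theorem \ref{thm:MP} by $O(1/t)$. Rounding a fixed finite set of levels to multiples of $\delta$ has an effect that vanishes as $\delta\to0$. Now let $t\to\infty$.
\end{proof}

We also need the interpolation bound of Guerra \cite{Gue}, Franz and Leone \cite{FL} and Panchenko and Talagrand \cite{PT}, in the presence of an arbitrary system.

\begin{lemma}\label{lem:interp}
Let $H$ be a system on $[n]$, let $W\subseteq[n]$ and $\alpha>0$, and let $\rho$ be a law. Obtain $H^1$ from $H$ by adding the cut function of the edges of $\G(n,\alpha)$ inside $W$. Obtain $H^0$ from $H$ by attaching $\Po(\alpha)$ independent reduced gadgets of law $\rho$ to each site of $W$. Then
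\[
\E\val(H^1)\le\E\val(H^0)-\frac{\alpha n}2\big(1-\|\rho\|^2\big)+\frac{\alpha(n-|W|)^2}{2n}.
\]
\end{lemma}

\begin{proof}
Let $H^t$ have edges at rate $t\alpha$ and gadgets at rate $(1-t)\alpha$, and put $w=|W|/n$. Adjoin to $H^t$ many independent gadgets of law $\rho$ as isolated sites. In the resulting system, let $k$ be the mean of $K_1$ over pairs in $W$, and let $k'$ be its mean between $W$ and a new site. Lemma \ref{lem:psd} gives $w^2k-2wk'+\|\rho\|^2\ge0$. Differentiating the Poisson rates, we get
\[
\frac d{dt}\E\val(H^t)=\frac{\alpha n}2\E\big[w^2(1-k)-2w(1-k')\big]\le\frac{\alpha n}2\big[(1-w)^2-1+\|\rho\|^2\big].\qedhere
\]
\end{proof}

\section{The optimal law}

\begin{lemma}\label{lem:even}
Let $\rho_t=\rho_0+tf$, $0\le t\le1$, be a segment of laws.
\begin{enumerate}[label=(\alph*)]
\item $\frac d{dt}\cP(\rho_t)=c\langle\rho_t-T\rho_t,f\rangle$.
\item If $\rho_0$ and $\rho_1$ are symmetric, then the second and fourth derivatives of $V(\rho_t)$ are nonpositive.
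\item Symmetrizing a law does not increase $\cP$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $a$ be a $\rho_t$-star. Differentiating the Poisson series term by term gives
\[
\frac{d^j}{dt^j}V(\rho_t)=c^j\int\E\val(a+\hat x_1+\dots+\hat x_j)\,df(x_1)\cdots df(x_j).
\]
Since $f$ has total mass zero, for $j=1$ this equals $-c\langle T\rho_t,f\rangle$, which proves (a).

For finite sums $B,B'$ of gadgets of the form $\hat x$, let $k(B,B')=\val(B)+\val(B')-\val(B+\overline{B'})$. This equals $K_J(B,B')$ once $J$ exceeds the number of summands, so $k$ is PSD. It is also bounded by the number of summands. Write $a$ as a sum of two independent \emph{half-stars}, each with $\Po(c/2)$ summands. For $j=2m$, let $\mu$ be the signed law of a half-star plus $\hat x_1+\dots+\hat x_m$ under $f^{\otimes m}$. Then $\mu$ has mass zero, and in (b) it is symmetric. So the $j$-th derivative equals $-c^j\iint k\,d\mu\,d\mu\le0$.

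For (c), let $B,B'$ be independent half-stars of $\rho$. A star of the symmetrized law is distributed as $B+\overline{B'}$. So symmetrizing changes $V$ by $\E k(B,\overline{B'})-\E k(B,B')$, which is nonpositive by the Cauchy--Schwarz inequality. By convexity, it does not increase $\|\rho\|$ either.
\end{proof}

For symmetric laws, (a) and the concavity of $V$ give
\begin{equation}\label{eq:descent}
\begin{aligned}
\cP(\rho')&\le\cP(\rho)+c\langle\rho-T\rho,\rho'-\rho\rangle+\tfrac c2\|\rho'-\rho\|^2,\\
\cP(T\rho)&\le\cP(\rho)-\tfrac c2\|T\rho-\rho\|^2 .
\end{aligned}
\end{equation}

\begin{lemma}\label{lem:pi}
There is a symmetric law $\pi$ that minimizes $\cP$ and satisfies $T\pi=\pi$. Let $L=c\,\E O_a$, where $a$ is a $\pi$-star. Then $\|L^kf\|\le\|f\|$ for every $k$ and every difference $f$ of two symmetric laws.
\end{lemma}

\begin{proof}
By compactness and Lemma \ref{lem:even}(c) there is a symmetric minimizer $\pi_0$, and $\|T\pi_0-\pi_0\|=0$ by \eqref{eq:descent}. The symmetric laws with $\|\rho-\pi_0\|=0$ form a compact convex set. By Lemma \ref{lem:even}(a) they are all minimizers, and by \eqref{eq:lip} the set is $T$-invariant. The Schauder--Tychonoff theorem provides $\pi$.

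For symmetric $\rho$, \eqref{eq:descent} gives
\[
\sum_{i\ge0}\|T^{i+1}\rho-T^i\rho\|^2\le\tfrac2c\big(\cP(\rho)-\cP(\pi)\big)\le\|\rho-\pi\|^2 .
\]
Hence $\|T^k\rho-\pi\|\le(1+\sqrt k)\|\rho-\pi\|$. Apply this to $\pi+t(\rho-\pi)$ and differentiate at $t=0$. By Lemma \ref{lem:op}, we get $\|L^k(\rho-\pi)\|\le(1+\sqrt k)\|\rho-\pi\|$. So $\|L^kf\|=O(\sqrt k)$. This sequence is log-convex, and is therefore nonincreasing.
\end{proof}

We fix such a $\pi$ for each $\delta$. No implied constant below depends on $\delta$ or on $\pi$. The next lemma measures the effect of moving some coins up by one level. A shift by one level is also used, for a different purpose, in \cite{OAI}.

\begin{lemma}\label{lem:delay}
Fix $Y$, and let $y\le Y$ be a level. Let $H$ be the cut function of a path whose vertices carry, in order, gadgets $x,a_1,\dots,a_R,x'$, where $R\ge0$. Let $S,S'$ be sets of level-$y$ coins of $x,x'$, and obtain $x^+,x'^+$ by moving them to level $y+\delta$. Let $I$ be the mutual information of $S$ and $S'$ under $Q^H$, given the other coins of level at most $y$. Then
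\begin{equation}\label{eq:delay}
\big\langle O_{a_R}\cdots O_{a_1}(\psi(x^+)-\psi(x)),\ \psi(x'^+)-\psi(x')\big\rangle=\delta I/y^2+O(\delta^2),
\end{equation}
with a constant polynomial in $Y$ and $\osc\max H$. Moreover, up to factors depending only on $Y$,
\begin{equation}\label{eq:trace}
I/y^2\asymp\E\tr(OCO^*C').
\end{equation}
Here $O=O_{a_R|_y}\cdots O_{a_1|_y}$, and the expectation is under the tilt of the path without $x$ and $x'$. The operator $C$ is the expected covariance of $\psi(x|_y)$ under $Q^x$, given the coins of level at most $y$ outside $S$, and $C'$ is defined likewise.
\end{lemma}

\begin{proof}
For any bounded $X$, let $\varphi(t)=\frac1t\log\E_Se^{tX_y}$, where $\E_S$ averages over $S$. Then $\val(X)=\val(\varphi(y))$, and moving $S$ up changes this to $\val(\varphi(y+\delta))$. We have $|\varphi'|\le(\osc X)^2$ and $|\varphi''|\le(\osc X)^3$. Also $\varphi'(y)=\KL(S)/y^2$, where $\KL(S)$ is the relative entropy, with respect to the uniform law, of the $Q^X$-law of $S$ given the other coins of level at most $y$. By Lemma \ref{lem:val}(b), the value changes by
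\begin{equation}\label{eq:shift}
\delta y^{-2}\,\E_{Q^X}\KL(S)+O(\delta^2).
\end{equation}
Apply this to $S$, $S'$ and $S\cup S'$. The mixed second difference of $\val(H)$ is minus the left side of \eqref{eq:delay}, and $\E[\KL(S)+\KL(S')-\KL(S\cup S')]=I$. This proves \eqref{eq:delay}.

Let $H^0$ be $H$ without the edges at $x$ and $x'$, and let $U=H_y-H^0_y\in[0,2]$. On $\F_y$, the tilt $Q^H$ has density between $e^{-2Y}$ and $e^{2Y}$ with respect to the product measure $Q^{H^0}$. Given the other coins, the law $q$ of $(S,S')$ is proportional to $e^{yU}\mu\otimes\mu'$, where $\mu,\mu'$ are the conditional laws under $Q^x,Q^{x'}$.

The mutual information of $q$ is the minimum of $\KL(q\|q')$ over product measures $q'$, attained at the product of the marginals. When $\log(dq/dq')$ is bounded, $\KL(q\|q')$ is comparable to its variance. So the mutual information is comparable to $y^2$ times the squared distance in $L^2(\mu\otimes\mu')$ from $U$ to the functions $g(S)+g'(S')$. By Lemma \ref{lem:op}, this squared distance is $\tr(O\Cov_\mu(\psi(x|_y))O^*\Cov_{\mu'}(\psi(x'|_y)))$. Averaging under $Q^{H^0}$ gives \eqref{eq:trace}.
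\end{proof}

\section{Trees with sparse sources}\label{sec:tree}

Fix $\theta\in(0,1)$ and a positive integer $Y$. Let $\cT_r$ be a Galton--Watson tree with offspring distribution $\Po((1-\theta)c)$, cut at depth $r$. To each vertex of depth less than $r$, attach $\Po(\theta c)$ reduced gadgets, called \emph{sources}. On each vertex of depth $r$, place a reduced \emph{boundary gadget}. All these gadgets are independent with law $\pi$. Adding the cut function of the tree and maximizing over all spins except that of the root gives a gadget $x^{(r)}$. It has law $\pi$, because $T\pi=\pi$.

In the \emph{tilted law} we first choose the tree and the gadgets, and then draw the coins from $Q^{x^{(r)}}$. Let $\cS_y$ be generated by the tree, the sources, and their coins of level at most $y$. Under the tilted law, put
\[
C_{r,y}=\E\Cov\big(\psi(x^{(r)}|_y)\mid\cS_y\big),\qquad u(r,y)=\|C_{r,y}\|_2\le1 .
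\]
The main result of this section is that the boundary is eventually forgotten.

\begin{proposition}\label{prop:endo}
$\lim_{r\to\infty}\limsup_{\delta\to0}u(r,Y)=0$.
\end{proposition}

The proof is by induction over the levels. Claim \ref{cl:jump} crosses any single level, and Claim \ref{cl:contract} crosses a whole interval of levels over which the tilt changes little. Throughout, $y\le Y$, and $o(1)$ refers to $\delta\to0$, uniformly in $y$.

We regard $x=x^{(R+r)}$ as a top tree $\cT$ of depth $R$, whose $N$ vertices of depth $R$ (its \emph{leaves}) carry independent copies $x_1,\dots,x_N$ of $x^{(r)}$. Let $|\cT|$ count the edges and sources of $\cT$. It has all exponential moments. Let $\E'$ refer to the law in which the coins of each $x_\ell$ follow $Q^{x_\ell}$ independently, while the sources in $\cT$ have uniform coins. Under this law the leaves are independent given $\cS_y$. The tilted law has density $\Lambda_y\le e^{Y|\cT|}$ with respect to it on $\F_y$.

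\begin{claim}\label{cl:jump}
If $y\ge2\delta$, then $u(R+r,y)^2\le O_Y\big((1-\theta)^R\big)+O_{Y,R}\big(u(r,y-\delta)\big)+o(1)$.
\end{claim}

\begin{proof}
Let $\rho^\pm$ be the law of a reduced gadget of law $\pi$ whose level-$y$ coin has been moved to level $y\pm\delta$. Both laws are symmetric. Moving all level-$y$ coins down replaces $\varphi(y)$ by $\varphi(y-\delta)$ in the proof of \eqref{eq:shift}, so the first-order effects of the two moves cancel:
\[
\cP(\rho^+)+\cP(\rho^-)-2\cP(\pi)=O(\delta^2).
\]
Let $f=\rho^+-\pi$, $\rho_t=\pi+tf$ and $g(t)=\cP(\rho_t)-\cP(\pi)$. As $\pi$ is a minimizer, $g(1)=O(\delta^2)$, and \eqref{eq:descent} gives $\|T\rho_1-\rho_1\|=O(\delta)$. Lemma \ref{lem:delay} with $R=0$ gives $\|f\|^2=O(\delta)$. Hence $g'(1)=O(\delta^{3/2})$, while $g(0)=g'(0)=0$.

By Lemma \ref{lem:even}(b) we have $g''''\le0$. So $g$ lies below the cubic that has the same values and derivatives at $0$ and $1$. Therefore $g(t)=O(\delta^{3/2})$, and $\|T\rho_t-\rho_t\|=O(\delta^{3/4})$ on all of $[0,1]$.

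Move the level-$y$ coins of the boundary gadgets of $x^{(R)}$ up by one level, and let $\rho^*$ be the law of the result. It is obtained from $\rho_1$ by $R$ applications of $\rho\mapsto T((1-\theta)\rho+\theta\pi)$. By the previous paragraph and \eqref{eq:lip},
\[
\|\rho^*-\pi\|\le(1-\theta)^R\|f\|+O(\delta^{3/4}).
\]
Let $C$ be the expected covariance of $\psi(x^{(R)}|_y)$, given the tree, the gadgets, and all coins of level at most $y$ except the moved ones. Lemma \ref{lem:delay}, applied to two independent copies joined by an edge, gives $\|\rho^*-\pi\|^2\ge\Omega_Y(\delta)\|C\|_2^2-O(\delta^2)$. Thus
\begin{equation}\label{eq:jump}
\|C\|_2\le O_Y\big((1-\theta)^R\big)+o(1).
\end{equation}

Now obtain $x^*$ from $x=x^{(R+r)}$ by fixing all coins of level less than $y$, and the level-$y$ coins of the sources in $\cT$. Let $w$ be a gadget all of whose coins are above level $y$. Then $e^{-yK(x^*,w)}$ is the tilted conditional expectation of $e^{-yK(x|_y,w)}$. By Observation \ref{obs:type},
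\[
\E\big(K(x|_y,w)-K(x^*,w)\big)^2\le e^{2Y}\|C\|_2 .
\]
By Lemma \ref{lem:op}, $K(x^*,w)$ is affine in each $\psi(x_\ell|_{y-\delta})$, with a gradient of norm at most $1$ that does not depend on $x_\ell$. The Efron--Stein inequality under $\E'$ and the bound on $\Lambda_y$ give $\E\Var(K(x^*,w)\mid\cS_y)=O_{Y,R}(u(r,y-\delta))$.

Finally, $C_{R+r,y}=\frac12\E\,\zeta\otimes\zeta$, where $\zeta=\psi(w)-\psi(w')$ and $w,w'$ are conditionally independent copies of $x|_y$ given $\cS_y$. Hence $u(R+r,y)^2\le2\sup_w\E\Var(K(x|_y,w)\mid\cS_y)$, and the claim follows from \eqref{eq:jump}.
\end{proof}

Let $\Lambda^\ell_y$ be the analogue of $\Lambda_y$ for the tree with leaf $\ell$ deleted. It does not depend on $x_\ell$, and it is within a factor $e^Y$ of $\Lambda_y$. Put
\[
\Gamma(r,y)=\E'\Big[N\sum_\ell{\Var}'(\Lambda_y^\ell\mid\cS_y)\Big].
\]

\begin{claim}\label{cl:contract}
There are $R$ and $\Gamma_0>0$, depending only on $c,\theta,Y$, such that $\Gamma(r,y)\le\Gamma_0$ implies $u(R+r,y)\le\frac12u(r,y)+o(1)$.
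\end{claim}

\begin{proof}
Write $C=C_{r,y}$ and $C'=C_{R+r,y}$, with norms $u$ and $u'$, and put $|\zeta|^2=\langle\zeta,C'\zeta\rangle$. We drop the index $y$ from $\Lambda$ and $\cS$. Let $\zeta_\ell=\psi(x_\ell|_y)-\E'[\psi(x_\ell|_y)\mid\cS]$. By Lemma \ref{lem:op}, $\psi(x|_y)$ is affine in $\zeta_\ell$. Its linear part $O_\ell$ is a product of $R$ contractions, and does not depend on $x_\ell$. Exposing the leaves one at a time gives
\[
\psi(x|_y)-\E'[\psi(x|_y)\mid\cS]=\sum_\ell\tilde O_\ell\zeta_\ell,
\]
where $\tilde O_\ell$ is a conditional expectation of $O_\ell$. The terms are orthogonal given $\cS$.

Let $\bar\Lambda=\E'[\Lambda\mid\cS]$ and $Z_\ell=|\Lambda^\ell-\E'[\Lambda^\ell\mid\cS]|$. Then $\Lambda\le e^{2Y}\bar\Lambda+e^Y\min_\ell Z_\ell$ and $\bar\Lambda\le e^Y(\Lambda^\ell+Z_\ell)$. We use orthogonality and Jensen's inequality for the term with $\bar\Lambda$, and the Cauchy--Schwarz inequality for the other term:
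\[
u'^2\le\E'\Big[\Lambda\Big|\sum_\ell\tilde O_\ell\zeta_\ell\Big|^2\Big]
\le e^{3Y}\E'\sum_\ell(\Lambda^\ell+Z_\ell)|O_\ell\zeta_\ell|^2+e^Y\E'\sum_\ell NZ_\ell|\tilde O_\ell\zeta_\ell|^2 .
\]
Only $\zeta_\ell$ depends on $x_\ell$. Averaging over $x_\ell$ turns $|O_\ell\zeta_\ell|^2$ into $\tr(O_\ell CO_\ell^*C')\le uu'$, and likewise for $\tilde O_\ell$. So the terms containing $Z_\ell$ contribute $O_{Y,R}(\sqrt{\Gamma(r,y)})\,uu'$.

Seen from a given leaf, the tree is a path of $R$ vertices carrying independent $\pi$-stars. So the remaining term equals $e^{3Y}(1-\theta)^Rc^R\,\E\tr(OCO^*C')$, with $O$ as in Lemma \ref{lem:delay} for such a path.

To bound it, take two conditionally independent copies of $x^{(r)}|_y$ given $\cS$, in reduced form. Form a gadget that chooses between them by a fair coin of level $y$. Let $f$ be the change in the law of this gadget when the coin is moved up by one level. Define $f'$ in the same way from $x^{(R+r)}$. Both are differences of symmetric laws, and the associated covariances are $C/2$ and $C'/2$. Lemmas \ref{lem:delay} and \ref{lem:pi} give
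\[
\begin{aligned}
\delta c^R\,\E\tr(OCO^*C')&\le O_Y(1)\,|\langle L^Rf,f'\rangle|+O(\delta^2)\\
&\le O_Y(1)\,\|f\|\|f'\|+O(\delta^2)\le O_Y(\delta)\,uu'+o(\delta).
\end{aligned}
\]
Altogether,
\[
u'^2\le\Big(O_Y\big((1-\theta)^R\big)+O_{Y,R}\big(\sqrt{\Gamma(r,y)}\big)\Big)uu'+o(1).
\]
Choose $R$ large and then $\Gamma_0$ small.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:endo}]
Take $R$ and $\Gamma_0$ from Claim \ref{cl:contract}. By Lemma \ref{lem:val}(b), $\log\Lambda^\ell_y=\delta\sum_{z<y}(W_y-W_z)$, where $0\le W_z\le|\cT|$. Each $W_z$ is affine in each $\psi(x_k|_z)$, with a gradient of norm at most $1$. The Efron--Stein inequality therefore gives
\begin{equation}\label{eq:Gamma}
\Gamma(r,y)=O\Big(\max_{\delta\le z\le y}u(r,z)+\delta^2\Big),\qquad\text{and clearly}\quad\Gamma(r,\delta)=O(\delta^2).
\end{equation}
Let $\Theta(y)=\E'[N\sum_\ell(\Lambda^\ell_y)^2]$. It is bounded, and by Observation \ref{obs:type} it does not depend on $r$. Since $\Lambda^\ell_y$ is a martingale in $y$, the function $\Theta$ is nondecreasing, and
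\begin{equation}\label{eq:window}
\Gamma(r,y')\le\Gamma(r,y)+\Theta(y')-\Theta(y)\qquad\text{for }y\le y'.
\end{equation}

Let $y_0=0$. While $y_i<Y$, let $y_{i+1}$ be the largest level up to $Y$ with $\Theta(y_{i+1})\le\Theta(y_i+\delta)+\Gamma_0/2$. The sequence reaches $Y$ in a number of steps bounded independently of $\delta$, and we keep it constant afterwards. We show by induction on $i$ that
\[
\lim_{r\to\infty}\limsup_{\delta\to0}\max_{\delta\le z\le y_i}u(r,z)=0 .
\]
Assume this for $i$. If $i\ge1$, Claim \ref{cl:jump}, applied with arbitrarily large depths, extends it to $z=y_i+\delta$. So for every $i\ge0$, \eqref{eq:Gamma} gives $\limsup_\delta\Gamma(r,y_i+\delta)<\Gamma_0/2$ for all large $r$. By \eqref{eq:window}, Claim \ref{cl:contract} then applies throughout $(y_i,y_{i+1}]$. Thus $\limsup_\delta\max_{y_i<z\le y_{i+1}}u(r,z)$ is at least halved whenever $r$ increases by $R$, which completes the induction.
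\end{proof}

A maximum cut has many vertices that can change sides at no cost, and the next lemma controls their interaction. Let $H$ be the system of $\cT_r$, with root $o$. For a set $\mathcal E$ of spin configurations, put $\loss(\mathcal E)=H_Y-(\max_{\sigma\in\mathcal E}H)_Y\ge0$. Given $B\ge1$ and $\eta\in(0,1)$, call a vertex $v$ \emph{linked} if there are spins $s,t$ with
\[
\loss(\sigma_o=s),\ \loss(\sigma_v=t)\le3B/Y\qquad\text{and}\qquad\loss(\sigma_o=s,\ \sigma_v=t)\ge\eta/2 .
\]

\begin{lemma}\label{lem:linked}
Let $1\le R<r$, let $Y$ be large in terms of $B$ and $\eta$, and let $\delta$ be small. Under the tilted law, the expected number of linked vertices of depth $R$ is at most $e^{O(B)}$, where the constant depends only on $c$.
\end{lemma}

\begin{proof}
The path from $o$ to a vertex $v$ of depth $R$ carries $R+1$ independent $\pi$-stars. Let $w_s(t)=-\one[t\ne s]$, so that $\hat w_{-s}(t)=\one[t=s]$. Attach $w_{-s}$ to $o$ and $w_{-t}$ to $v$, where $s$ and $t$ are chosen by fair coins of level $Y$. Let $f$ be the change in $\psi$ of such a gadget when its coin is moved up. By \eqref{eq:delay}, $\|f\|^2\le\delta Y^{-2}\log2+O(\delta^2)$. Since $\langle L^{R+1}f,f\rangle\le\|f\|^2$, the mutual information $I$ of the two coins satisfies $c^{R+1}\E I\le1$.

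Given the other coins of level at most $Y$, the law of $(s,t)$ is proportional to a weight $q(s,t)\le1$. By Lemma \ref{lem:val}(a,c),
\[
e^{-Y\loss(\sigma_o=s,\,\sigma_v=t)}\le q(s,t)\le e^{-Y\loss(\sigma_o=s,\,\sigma_v=t)}+e^{-Y}.
\]
Lemma \ref{lem:val}(c) also shows that the total weight lies in $[1,4]$. Hence the two new gadgets change the tilt of the other coins on $\F_Y$ by a factor of at most $4$. If $v$ is linked, then some pair $(s,t)$ has probability at most $2e^{-Y\eta/2}$, while both of its marginal probabilities are at least $e^{-3B}/4$. By Pinsker's inequality, the mutual information is then at least $e^{-O(B)}$. There are at most $c^R$ vertices of depth $R$ in expectation, and the lemma follows.
\end{proof}

\section{Proof of Theorem \ref{thm:rule}}

The rule simulates sources in place of the deleted edges and estimates the level-$Y$ fields from them. We first construct it, and then use interpolation twice to show that it accounts for every nearly maximum cut.

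Let $\eta\le\gamma/2$ be a small power of $\frac12$. We choose
\[
\Delta,\quad B,\quad R,\quad Y,\quad 1/\theta,\quad r_0
\]
in this order, each large in terms of $\eta$ and its predecessors, and we put $r=r_0+R+2$. We may assume $D\ge r$. Put $\varrho=D+2$, and choose a small $\lambda>0$ and then a small $\delta$.

\subsection{The local rule}

For a gadget $x$, let
\[
m(x)=(\hat x(+))_Y-(\hat x(-))_Y=\langle\psi(x|_Y),\psi(w_-)-\psi(w_+)\rangle\in[-1,1].
\]
By Proposition \ref{prop:endo}, $m(x^{(r_0)})$ has an $\cS_Y$-measurable estimate in $[-1,1]$ whose mean square error is as small as we wish.

Generate the $\Po(\theta c)$ sources of a vertex from one uniform variable, and their level-$y$ coins from one coin of level $y$. By approximation, we may assume that the estimate reads only a fixed number of binary digits of the first variable and of the coins of level at most $Y$. The \emph{label} of a vertex $v$ consists of these digits and some further independent bits. The further bits declare $v$ \emph{void} with probability $\eta$, and give each of the two \emph{literals} $(v,\pm)$ a uniform weight in $\{1,\dots,1/\eta\}$. Before tilting, the labels are uniform in a finite set $\Xi$. Let $\nu$ be the law of the $D$-view of the root of $\cT_\varrho$ under the tilted law, with half-edges numbered at random.

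In a labeled graph, let $m_{u\to v}$ be the estimate computed from the tree of non-backtracking walks that start at $u$ and do not begin with the edge $uv$. Put
\[
F_v=\sum_{u\sim v}m_{u\to v},\qquad g_{uv}(s,t)=\one[s\ne t]+\tfrac12(F_u-m_{v\to u})s+\tfrac12(F_v-m_{u\to v})t,
\]
and let $d_{uv}=\max g_{uv}-g_{uv}$. Then $0\le d_{uv}\le\deg u+\deg v$, and
\begin{equation}\label{eq:repar}
\cut(\sigma)=\sum_{uv}g_{uv}(\sigma_u,\sigma_v)-\frac12\sum_v(\deg v-1)F_v\sigma_v .
\end{equation}
By averaging, there is $b\in[B/Y,2B/Y]$ such that $\nu(b-12/Y<|F_o|\le b)\le12/B$. Call $v$ \emph{free} if $|F_v|\le b$, and \emph{frozen} otherwise. For adjacent free non-void vertices $u,v$, draw an \emph{implication} $(u,s)\to(v,t)$ whenever $d_{uv}(s,-t)>\eta$. The \emph{cone} of a literal is the set of literals reachable from it by at most $R$ implications, computed in the view. Its \emph{height} is the total weight of its cone.

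The rule $\tau$ gives a frozen vertex the sign of $F_v$. It gives a free vertex the spin whose literal has smaller height, breaking ties arbitrarily. This is a local version of the 2-SAT algorithm of Aspvall, Plass and Tarjan \cite{APT}.

Call $v$ \emph{regular} if it is not void and, in case it is free, the following hold:
\begin{enumerate}[label=(\roman*),nosep]
\item $d_{vu}(s,\tau_u)\le\eta$ for both spins $s$ and every frozen neighbor $u$;
\item the cones of $(v,+)$ and $(v,-)$ are closed under implications, and the two heights differ.
\end{enumerate}
Regularity is a property of the $r$-view. Say that $\sigma$ \emph{disagrees} at $v$ if $\sigma_vF_v<-b$, or if $d_{vu}(\sigma_v,\sigma_u)>\eta$ for some neighbor $u$. Let $\chi_v(\sigma)$ be the indicator of this event.

\begin{claim}\label{cl:tree}
Under $\nu$, the root is regular with probability $1-O(\eta)$. Moreover, the system $H$ of $\cT_\varrho$ satisfies $\E[\val(H+\mu\chi_o)-\val(H)]\le\mu\eta^2$ for $0\le\mu\le B/(2Y)$.
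\end{claim}

\begin{proof}
Let $\mathcal G_1$ be the event that $\deg o\le\Delta$ and that no vertex of depth at most $R+2$ has a source. It fails with probability at most $\eta^2/2$. Let $\mathcal G_2$ be the event that the errors of the estimates $m_{u\to v}$, over all directed edges up to depth $R+2$, sum to at most $1/Y$.

The subtree behind such an edge is a Galton--Watson tree. If the edge points away from $o$, it is biased by the size of one of its first $R+2$ generations. The rest of the tree changes the tilt of its coins on $\F_Y$ by a factor of at most $e^Y$. By Observation \ref{obs:type} and the Cauchy--Schwarz inequality, the choice of $r_0$ therefore makes $\Pr(\mathcal G_2^c)$ as small as we wish.

Assume that both events hold. With exact values of $m$, Lemma \ref{lem:val}(a) shows that $\loss(\sigma_v=s)+\frac12F_vs$ does not depend on $s$, and $\loss(\sigma_u=s,\sigma_v=t)+g_{uv}(s,t)$ does not depend on $(s,t)$. Using Lemma \ref{lem:val}(c), we get, up to depth $R+1$,
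\begin{equation}\label{eq:loss}
|\loss(\sigma_v=s)-(sF_v)_-|\le2/Y,\qquad|\loss(\sigma_u=s,\sigma_v=t)-d_{uv}(s,t)|\le3/Y,
\end{equation}
and consequently
\begin{equation}\label{eq:arc}
\big|(sF_u)_--\min_td_{uv}(s,t)\big|\le6/Y .
\end{equation}

Suppose that $|F_o|\le b-12/Y$, and let $u$ be a neighbor of $o$. By \eqref{eq:arc}, for each $s$ there is $t$ with $d_{ou}(s,t)\le b-6/Y\le\eta$, and then $(tF_u)_-\le b$. If $u$ is frozen, this forces $t=\tau_u$, so (i) holds.

By \eqref{eq:arc}, no literal implies both literals of a neighbor. So a chain of implications that returns along an edge comes back to the literal it left. In particular, the two cones of $o$ are different, and their heights coincide with probability at most $\eta$.

If one of these cones is not closed, then there is a chain $(v_0,s_0)\to\dots\to(v_R,s_R)$ along a path from $v_0=o$ to depth $R$. Every configuration with $\sigma_o=s_0$ and $\sigma_{v_R}=-s_R$ violates one of these $R$ implications. By \eqref{eq:loss} and Lemma \ref{lem:val}(c), this set of configurations has loss at least $\eta-(3+\log R)/Y\ge\eta/2$. Hence $v_R$ is linked. The path has no void vertex, and void vertices are chosen independently. So Lemma \ref{lem:linked} bounds the probability of such a chain by $(1-\eta)^Re^{O(B)}\le\eta$. This proves the first assertion.

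By convexity, it suffices to prove the second assertion for $\mu=B/(2Y)$. Let $W=(H+\mu\chi_o)_Y-H_Y$, so that always $W\le\mu$. On $\mathcal G_1\cap\mathcal G_2$, the set $\{\chi_o=1\}$ is a union of at most $4\Delta+1$ sets, each of loss at least $\mu$ by \eqref{eq:loss}. So there $W\le\log(4\Delta+2)/Y$. By Lemma \ref{lem:val}(b), the expectation in question is at most
\[
\mu\Pr(\mathcal G_1^c)+\frac{\log(4\Delta+2)+e^{B/2}\Pr(\mathcal G_2^c)}Y\le\mu\eta^2.\qedhere
\]
\end{proof}

\begin{claim}\label{cl:path}
W.h.p.\ $G'$ has the following property for all $\xi$ and $\sigma$. If $O(\eta)n$ vertices are irregular and $\sigma$ disagrees at $O(\eta)n$ vertices, then $\beta_{G'}(\sigma,\tau(\xi))\le\un_{G'}(\sigma)+O(\eta^{1/4})n$.
\end{claim}

\begin{proof}
W.h.p.\ the degrees are at most $\log n$, their fourth powers sum to $O(n)$, and all but $o(n)$ balls of radius $r+1$ are trees. Call $v$ \emph{good} if its ball is a tree, it is regular, and $\sigma$ does not disagree at it.

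Both $\sigma$ and $\tau=\tau(\xi)$ satisfy every implication $p\to q$ between literals of good vertices. For $\sigma$ this holds by definition. For $\tau$, let $h$ denote height, and note that also $\bar q\to\bar p$. If $p$ were true and $q$ false, we would get $h(p)<h(\bar p)\le h(\bar q)<h(q)\le h(p)$.

Start from $\sigma$ and go through the good free vertices $v$. For each of them, set to $\tau$ all vertices reachable from $(v,\tau_v)$ by implications between good vertices. At the end, set the remaining vertices to $\tau$ in any order. Each batch has polylogarithmic total degree, so we may ignore the states inside a batch.

Every other state $\sigma'$ satisfies all implications between good vertices, since the set of processed vertices is closed under following implications from $\tau$. Together with (i), this gives $d_{uv}(\sigma'_u,\sigma'_v)\le\eta$ on every edge with two good ends. By \eqref{eq:repar},
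\[
\cut(\sigma)-\cut(\sigma')\le\sum_{uv}d_{uv}(\sigma'_u,\sigma'_v)+\sum_{v:\,\sigma_v\ne\sigma'_v}|F_v|\deg v .
\]
A good vertex in the last sum is free, so it has $|F_v|\le b\le\eta$. Thus the good vertices and the edges between them contribute $O(\eta)n$. The rest contribute $O(\eta^{1/4})n$ by the Cauchy--Schwarz inequality.
\end{proof}

\subsection{Every nearly maximum cut is reached}

Fix a finite set of $D$-views of $\nu$-measure at least $1-\eta$, and let $\mathcal A$ range over the finite algebra generated by its elements. Define the \emph{score}
\[
s(\sigma,\xi)=\frac1n\sum_v\chi_v(\sigma)+\max_{\mathcal A}\big(\St_D(\xi)(\mathcal A)-\nu(\mathcal A)\big)\in[0,2].
\]
If $s(\sigma,\xi)\le\eta$, then $\TV(\St_D(\xi),\nu)\le2\eta$. By Claims \ref{cl:tree} and \ref{cl:path}, both conclusions of Theorem \ref{thm:rule} then hold for $\sigma$ and $\xi$.

Let $H$ now be $\cut_{G'}$ with $\Po(\theta c)$ sources attached to each vertex, and let $\xi$ be the corresponding labeling. Put
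\[
\mu=\frac{\eta^2}Y,\qquad\kappa=\frac{\lambda\mu\eta}4,\qquad
\mathcal M=nV(\pi)-\frac{(1-\theta)cn}2\big(1-\|\pi\|^2\big),
\]
and let $X=\max_\sigma\big(H(\sigma)+\frac{2\kappa n}\eta s(\sigma,\xi)\big)$.

\begin{claim}\label{cl:penalty}
$\E\val(X)\le\mathcal M+5\eta\kappa n$ for large $n$.
\end{claim}

\begin{proof}
Fix $\mathcal A$, and let $\Pi_v=\frac\mu2\big(\chi_v+\one[\text{the view of $v$ is in }\mathcal A]-\nu(\mathcal A)\big)$. On $\cT_\varrho$, adding $\Pi_o$ raises the expected value by at most $\frac12(\mu\eta^2+Y\mu^2)=\mu\eta^2$. This follows from convexity, Claim \ref{cl:tree} and Lemma \ref{lem:val}(b).

Let $U$ contain each vertex independently with probability $\lambda$. By convexity,
\[
\E\val\Big(H+\lambda\sum_v\Pi_v\Big)\le\E\val\Big(H+\sum_{v\in U}\Pi_v\Big).
\]
Expose all edges of $G'$ that meet a vertex at distance less than $\varrho$ from $U$, and let $W$ be the set of the other vertices. The $\Pi_v$ with $v\in U$ do not depend on the edges inside $W$, which are still independent Poisson variables. Apply Lemma \ref{lem:interp} to these edges, with $\alpha=(1-\theta)c$ and $\rho=\pi$. Its last term has expectation $O_\varrho(\lambda^2)n+o(n)$.

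The resulting system splits according to the components of the exposed graph, and each vertex of $W$ now carries a $\pi$-star. Such a vertex contributes $V(\pi)$ in expectation if it is isolated. Apart from components of expected total size $O_\varrho(\lambda^2)n+o(n)$, each remaining component is a copy of $\cT_\varrho$ around one vertex of $U$. In $\cT_\varrho$, the value of the subtree below a vertex exceeds the sum of the values of the subtrees below its children by $V(\pi)$ in expectation. So without the $\Pi_v$, these components also contribute $V(\pi)$ per vertex. Therefore
\[
\E\val\Big(H+\lambda\sum_v\Pi_v\Big)\le\mathcal M+\lambda\mu\eta^2n+O_\varrho(\lambda^2)n+o(n).
\]
Here $\lambda\mu\eta^2=4\eta\kappa$, and the next term is at most $\eta\kappa n/2$ by the choice of $\lambda$.

It remains to take the maximum over the finitely many $\mathcal A$. Moving it outside $\val$ costs $O_\delta(1)$, by Lemma \ref{lem:val}(c) at level $\delta$ and \eqref{eq:rec}. Moving it outside $\E$ costs $o(n)$, since each of these values has variance $O(n)$ by the Efron--Stein inequality.
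\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rule}]
Consider partial assignments $a\in\{\pm1\}^A$ with $|A|\le\eta^2n$. There are at most $e^{\eta n/2}$ of them. Let $\mathcal O(a)$ be the set of extensions of $a$ whose cut in $G'$ is within $\kappa n$ of that of the best extension. A labeling $\xi$ \emph{serves} $a$ if $s(\sigma,\xi)\le\eta$ for all $\sigma\in\mathcal O(a)$. Call $a$ \emph{popular} if at least an $e^{-\eta n}$ fraction of the labelings serve it. Call $\sigma$ \emph{covered} if $\sigma\in\mathcal O(a)$ for some popular $a$. These notions depend only on $G'$. It suffices to show that all nearly maximum cuts of $G$ are covered.

Let $N\sim\Po(\theta cn)$ be the number of sources in $H$. Let $\mathcal E$ be the event that $N>\eta^2n$ or that $\xi$ serves some unpopular $a$. Before tilting, $\Pr(\mathcal E)\le2e^{-\eta n/2}$. We claim that
\begin{equation}\label{eq:cover}
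\max_\sigma\big(H(\sigma)-\kappa n\one[\sigma\text{ is covered}]\big)\le X-\kappa n+\kappa n\one_{\mathcal E}.
\end{equation}
As $H\le X$, we only need to consider an uncovered $\sigma$ outside $\mathcal E$. Let $a$ be the restriction of $\sigma$ to the vertices that have sources. The source terms of $H$ are the same for all extensions of $a$. If $\sigma\notin\mathcal O(a)$, then $H(\sigma)\le\max H-\kappa n\le X-\kappa n$. Otherwise $a$ is unpopular, so some $\sigma'\in\mathcal O(a)$ has $s(\sigma',\xi)>\eta$. Then $H(\sigma)\le H(\sigma')+\kappa n\le X-\kappa n$. This proves \eqref{eq:cover}.

As a function of the coins, $X$ has oscillation at most $N+\lambda n$, and $\mathcal E$ is $\F_Y$-measurable. By Lemma \ref{lem:val}(b), the last term of \eqref{eq:cover} raises the expected value by at most $e^{Y(\kappa+\lambda)n}\E[e^{YN}\one_{\mathcal E}]$. By the Cauchy--Schwarz inequality this is $o(1)$, because $\theta ce^{2Y}$ and $Y\lambda$ are much smaller than $\eta$.

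Now let $Z=\max_\sigma(\cut_G(\sigma)-\kappa n\one[\sigma\text{ is covered}])$. The deleted edges form a copy of $\G(n,\theta c)$ that is independent of $G'$. Apply Lemma \ref{lem:interp} to them, and then use \eqref{eq:cover}, Claim \ref{cl:penalty} and Corollary \ref{cor:MP}:
\[
\E Z\le n\cP(\pi)-\kappa n+5\eta\kappa n+o(n)\le\E\,\MC(G)-\kappa n+6\eta\kappa n .
\]
In the last step it is important that $\kappa$ was fixed before $\delta$.

The variable $Z-\MC(G)+\kappa n$ is nonnegative. It is at least $\kappa n/2$ if some uncovered $\sigma$ has $\un_G(\sigma)\le\dist(G)+\kappa n/2$. By Markov's inequality, this happens with probability at most $12\eta$. The theorem follows with $\kappa/2$ in place of $\kappa$.
\end{proof}

\section{Proof of Theorem \ref{thm:cluster}}

We think of the views as being computed by passing messages. We show that the message statistics of all but very rare labelings can be imitated by an ordinary randomized protocol in which a few vertices lie. The outputs of this protocol are easily joined to one another, and a comparison of configuration models joins them to $\tau(\xi)$.

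We first reduce to bounded degrees. Delete all edges at vertices of degree greater than $\Delta$. If $\Delta=\Delta(c,\varepsilon,r)$ is large, then \whp the vertices within distance $r$ of a deleted edge have total degree at most $\varepsilon n$. So all barriers and cut sizes in question change by $O(\varepsilon)n$. Views in the new graph are determined by slightly deeper views in the old one. Given its degrees, the new graph is a uniform pairing of half-edges.

We may thus assume that $G$ is a configuration model with fixed degrees, all at most $\Delta$, with $\sum_v(\deg v)^2=O(n)$, and with average degree $\bar d>0$. W.h.p.\ all but $o(n)$ balls of any fixed radius are trees. It suffices to prove the theorem with $O(\varepsilon)$ in place of $\varepsilon$. Implied constants multiplying powers of $\varepsilon$ and $\gamma$ depend only on $c$.

Let $k=r+1$. For a half-edge $e$ at $v$ with partner $\bar e$, define the \emph{honest messages}, outgoing and incoming, by
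\[
a_0(e)=\emptyset,\qquad b_t(e)=a_t(\bar e),\qquad a_t(e)=\big(\xi_v,(b_{t-1}(e'))_{e'\ne e}\big)\quad(1\le t\le k),
\]
where $e'$ runs over the half-edges at $v$. Note that $a_t$ determines $a_{t-1}$. For a given depth $j\ge k$, the \emph{shape} of $e$ is the pair of unlabeled trees of depth $j$ on the two sides of its edge, with all half-edge numbers, including those of $e$ and $\bar e$. The shape $\Sigma$ of a vertex is the list of the shapes of its half-edges. Any pairing that matches the shapes consistently produces the same shapes. So, given the shapes, the pairing is uniform among the consistent ones.

For a uniformly random vertex, let $S_t=(\Sigma,\xi_v,(b_t(e))_e)$. For a uniformly random half-edge, let $E_t=(\text{shape},a_t,b_t)$. The law $\nu$ of $S_k$ is the \emph{profile} of $\xi$ at depth $j$. There are $n^{O(1)}$ possible profiles. The variable $S_k$ determines $\tau_v$, and $E_k$ determines $\tau$ at both ends of the edge. In particular, $\un_G(\tau(\xi))$ is a function of $\nu$, which we denote by $\un(\nu)$. Call $\nu$ \emph{tame} if
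\[
\mathcal R(\nu):=\log|\Xi|-\ent(S_k\mid\Sigma)+\frac{\bar d}2\ent(E_k\mid E_0)\le3\gamma
\qquad\text{and}\qquad\bar d\,I(E_k;\Sigma\mid E_0)\le\gamma .
\]
The quantity $\mathcal R$ is the usual vertex--edge entropy balance \cite{Bow,BC,BS}. Decompositions of it similar to the one in Claim \ref{cl:protocol} appear in \cite{BC,RY}.

\begin{claim}\label{cl:tame}
There is $j_0=j_0(\Delta,r,\gamma)$ such that \whp all but an $e^{-5\gamma n/2}$ fraction of the labelings have a tame profile at some depth $j\le j_0$.
\end{claim}

\begin{proof}
Fix $j$ and the shapes. There are at most $e^{n\ent(S_k\mid\Sigma)}$ ways to assign values of $S_k$ to the vertices according to $\nu$. By Stirling's formula, a uniform consistent pairing matches the messages of such an assignment with probability $n^{O(1)}\exp(-\frac{\bar dn}2\ent(E_k\mid E_0))$. So a uniform labeling has profile $\nu$ with probability at most $n^{O(1)}e^{-n\mathcal R(\nu)}$. By Markov's inequality, this gives the first condition, simultaneously for any bounded range of depths.

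Let $J_j$ be $\bar d$ times the relative entropy of $(a_k,b_k)$ with respect to uniform labels, given the shape of depth $j$. Split the half-edges whose $k$-neighborhoods are trees into $q=q(\Delta,r)$ classes, so that the neighborhoods within a class are disjoint. Within a class, the label patterns are independent and uniform. By the method of types, outside an $n^{O(1)}e^{-n}$ fraction of the labelings, the size of each class times its empirical relative entropy is at most $n$. By convexity, $J_j\le q+1$ throughout any bounded range of depths. Hence $J_{j+1}-J_j\le\gamma$ for some $k\le j\le k+(q+1)/\gamma$. The shape of $e$ at depth $j+1$ determines $\Sigma$, so this difference is at least $\bar d\,I(E_k;\Sigma\mid E_0)$.
\end{proof}

In a \emph{protocol}, each vertex picks a label and then sends messages for $k$ rounds, using only its shape, its private randomness and the messages received so far. Its \emph{transcript} consists of its shape, its label, and all the messages it sent and received. It outputs the spin that $\tau$ computes from its shape, its label and the received messages. We regard a profile as a law on honest transcripts.

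\begin{claim}\label{cl:protocol}
For every tame $\nu$ there is a protocol with the following property. At every vertex whose ball of radius $k+1$ is a tree, the law $\tilde\nu(\cdot\mid\Sigma)$ of the transcript depends only on the shape. Giving $\Sigma$ the same law as under $\nu$, we have $\TV(\tilde\nu,\nu)=O(\gamma^{1/4})$.
\end{claim}

\begin{proof}
The \emph{target} behavior on a half-edge is to send $a_t$ with its conditional law under $\nu$ given $E_{t-1}$. Let $\nu^\circ$ be the law of the transcript of a vertex that picks a uniform label and behaves honestly, while its neighbors independently follow the target behavior. Then
\[
\KL(\nu\|\nu^\circ)=\big(\log|\Xi|-\ent(S_0\mid\Sigma)\big)+\sum_{t=1}^k\ell_t,\qquad
\ell_t=\bar d\,\ent(b_t\mid E_{t-1})-\ent(S_t\mid S_{t-1}).
\]
Let $I_t=I(a_t;b_t\mid E_{t-1})$. Since $S_{t-1}$ determines $(E_{t-1},a_t)$ on each half-edge, we have $\ell_t\ge\bar dI_t$. By the symmetry between the two ends of an edge, $\ent(E_t\mid E_{t-1})=2\ent(b_t\mid E_{t-1})-I_t$. Hence $\mathcal R(\nu)=\KL(\nu\|\nu^\circ)-\frac{\bar d}2\sum_tI_t$, and so
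\[
\bar d\sum_tI_t\le\KL(\nu\|\nu^\circ)\le2\mathcal R(\nu)\le6\gamma .
\]

Let $\omega_e$ be the law of $(a_k,b_k)$ when both ends of the edge follow the target behavior. The average over $e$ of $\KL(\nu(a_k,b_k\mid\Sigma,E_0)\|\omega_e)$ equals $\sum_tI_t+I(E_k;\Sigma\mid E_0)\le7\gamma/\bar d$. Let $t_e$ be the total variation distance between $\omega_e$ and $\nu^\circ(a_k,b_k\mid\Sigma,E_0)$. The inequalities of Pinsker and Cauchy--Schwarz give
\begin{equation}\label{eq:te}
\frac1n\sum_et_e=O(\sqrt\gamma).
\end{equation}

We now modify the honest behavior so that it matches the target \emph{exactly} on every half-edge. This prevents errors from spreading. Fix a shape and a half-edge $e$. Suppose that the messages $b_1,\dots,b_{t-1}$ are fed into $e$, and that the other neighbors follow the target behavior. Let $q_t(a_t)$ be the probability that an honest vertex sends $a_1,\dots,a_t$ on $e$, and let $p_t(a_t)$ be the same probability for the target behavior.

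Put $z=\gamma^{1/4}$. With probability $z$, the vertex is a \emph{liar} from the start. Otherwise it is honest until the first round $t$ in which, on some half-edge, its honest message would satisfy $(1-z)q_t(a_t)>p_t(a_t)$. From that round on it is a liar.

Let $h_t(a_t)$ be the probability, in the experiment defining $q_t$, that the vertex is honest through round $t$ and sends $a_1,\dots,a_t$. By construction, $h_t\le p_t$. A liar that has sent $a_{t-1}$ on $e$ picks an extension $a_t$ with probability proportional to $p_t(a_t)-h_t(a_t)$. By induction on $t$, the probability of having sent $a_{t-1}$ and being a liar in round $t$ is
\[
p_{t-1}(a_{t-1})-\sum_{a_t}h_t(a_t)=\sum_{a_t}\big(p_t(a_t)-h_t(a_t)\big).
\]
So $a_t$ is sent with total probability exactly $p_t(a_t)$.

Thus a vertex follows the target behavior on $e$ through round $t$ whenever its other neighbors do so through round $t-1$. By induction, in a tree the branches at each vertex independently follow the target behavior. This proves the first assertion.

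The event that the honest messages ever violate the inequality on $e$ has $\omega_e$-probability at most $1-z$ times its $\nu^\circ$-probability. So the latter is at most $t_e/z$. By \eqref{eq:te}, $\TV(\tilde\nu,\nu^\circ)\le z+O(\sqrt\gamma)/z=O(\gamma^{1/4})$. Pinsker's inequality gives $\TV(\nu^\circ,\nu)=O(\sqrt\gamma)$.
\end{proof}

\begin{claim}\label{cl:conc}
Fix the depth and the shapes, and run two protocols independently. The \emph{record} of a vertex is its pair of transcripts. Let $\beta$ be the barrier between the two outputs, and let $\bar\beta$ be its expectation given all the records. Then
\[
\Pr(|\beta-\bar\beta|>\varepsilon n)\le2e^{-\Omega(\varepsilon^2n)}.
\]
Moreover, $\bar\beta$ depends only on the empirical law of the records, and not on the protocols. It changes by $O(\sqrt t\,)n$ when this law changes by $t$ in total variation.
\end{claim}

\begin{proof}
For any pairing that matches the shapes and the messages, the probability of the records is the same product of one factor per vertex. So, given the records, the pairing is uniform among such pairings, and the two outputs are fixed. This is a product of independent uniform matchings, one for each possible content of an edge. Switching two edges changes $\beta$ by at most $2$, so Azuma's inequality gives the first assertion.

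If two empirical laws differ by $t$, we can renumber the vertices so that the records agree outside a set of $tn$ vertices. These have $O(\sqrt t\,)n$ half-edges. Removing two compatible half-edges from a uniform matching, and joining their former partners if necessary, leaves a uniform matching. Hence the two graphs can be coupled so that they differ in $O(\sqrt t\,)n$ edges. The last assertion follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cluster}]
Let $\gamma$ be small in terms of $c$ and $\varepsilon$. Choose $D$ so that $\St_D$ determines the profiles at all depths up to $j_0$. For each such depth and each possible tame $\nu$, let $A_\nu$ be the random output of the protocol from Claim \ref{cl:protocol}. All statements below hold \whp simultaneously for these $n^{O(1)}$ protocols.

First we join two runs of the protocol. If both ends of an edge have honest transcripts, then their outputs are read off from $E_k$. So Claim \ref{cl:protocol} gives $\E\un_G(A_\nu)\le\un(\nu)+\varepsilon n$. Given two independent runs $A_\nu,A'_\nu$, replace the private randomness of the first by that of the second, one vertex at a time. Each step changes a bounded number of spins, and each intermediate output has the law of $A_\nu$. By Azuma's inequality and a union bound, with probability $1-o(1)$,
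\begin{equation}\label{eq:two}
\beta_G(A_\nu,A'_\nu)\le\un(\nu)+2\varepsilon n .
\end{equation}
By the law of large numbers, the empirical law of the records of these two runs is within $o(1)$ of $\tilde\nu\otimes\tilde\nu$, where the product is taken conditionally on the shape. By \eqref{eq:two} and Claim \ref{cl:conc}, some empirical law within $o(1)$ of $\tilde\nu\otimes\tilde\nu$ therefore has $\bar\beta\le\un(\nu)+3\varepsilon n$.

Next, apply Claim \ref{cl:conc} to the honest protocol with uniform labels $\xi$ and to the protocol of $\nu$. By Markov's inequality, all but an $e^{-\Omega(\varepsilon^2n)}$ fraction of the labelings satisfy
\[
\Pr\big(\beta_G(\tau(\xi),A_\nu)\le\bar\beta+\varepsilon n\ \big|\ G,\xi\big)\ge\tfrac34\qquad\text{for every tame }\nu .
\]
Discard the other labelings, and also those excluded in Claim \ref{cl:tame}. In total we discard less than an $e^{-2\gamma n}$ fraction.

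Let $\xi,\xi'$ be two remaining labelings with $\TV(\St_D(\xi),\St_D(\xi'))\le2\gamma$. Choose a depth at which the profile $\nu$ of $\xi$ is tame, and let $\nu'$ be the profile of $\xi'$ at that depth. With probability $1-o(1)$, the records of $(\xi,A_\nu)$ and of $(\xi',A_\nu)$ have empirical laws within $o(1)$ of $\nu\otimes\tilde\nu$ and $\nu'\otimes\tilde\nu$. Both are within $O(\gamma^{1/4})$ of $\tilde\nu\otimes\tilde\nu$, so both have $\bar\beta\le\un(\nu)+4\varepsilon n$. Hence, with probability at least $\frac12-o(1)$, a single output $A_\nu$ has barrier at most $\un(\nu)+5\varepsilon n$ to both $\tau(\xi)$ and $\tau(\xi')$. Since $\un(\nu)=\un_G(\tau(\xi))$, the proof is complete.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}

Take $\gamma$ from Theorem \ref{thm:cluster}, and then $\theta$ and $r$ from Theorem \ref{thm:rule}. Take $D$ from Theorem \ref{thm:cluster} with $c'=(1-\theta)c$, and then $\kappa,\Xi,\tau,\nu$ from Theorem \ref{thm:rule}. Let $G\sim\G(n,c)$. With probability at least $\frac13$, the conclusions of both theorems hold for $G'$, the graph $G$ has at most $cn$ edges, and at most $c\varepsilon n$ edges were deleted.

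On this event, let $\un_G(\sigma),\un_G(\sigma')\le\dist(G)+\kappa n$. Since $e^{-\gamma n}>e^{-2\gamma n}$, Theorem \ref{thm:rule} provides labelings $\xi$ for $\sigma$ and $\xi'$ for $\sigma'$ that were not discarded. Their statistics are within $2\gamma$ of each other. Going from $\sigma$ to $\tau(\xi)$, then to $\tau(\xi')$, and then to $\sigma'$, we find that $\beta_G(\sigma,\sigma')\le\dist(G)+(2+c)\varepsilon n$.

It remains to boost the probability. Put
\[
\Psi(G)=\max_{\sigma,\sigma'}\Big[\beta_G(\sigma,\sigma')-\dist(G)-\frac c\kappa\big(\un_G(\sigma)+\un_G(\sigma')-2\,\dist(G)\big)\Big].
\]
On the event above, all pairs not yet considered make the bracket negative, so $\Psi(G)\le(2+c)\varepsilon n$. Adding an edge changes $\Psi$ by a bounded amount, so $\Var\Psi=O(n)$. Hence $\Psi(G)\le(3+c)\varepsilon n$ \whp The models $\G(n,c)$ and $G(n,\frac cn)$ can be coupled to differ in $O(1)$ edges in expectation, so \whp $\Psi\le(4+c)\varepsilon n$ for $G(n,\frac cn)$. Then any two bipartitions within $\varepsilon\kappa n/c$ of the optimum have barrier at most $\dist(G)+(6+c)\varepsilon n$. Rescaling $\varepsilon$ completes the proof.\qed

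\section{Concluding Remarks and Open Problems}

We showed that passing between two maximum cuts of $G(n,\frac cn)$ costs $o(n)$ edges. The proof gives no useful rate, because it relies on Theorem \ref{thm:MP} only qualitatively. It would be interesting to bound the cost by $n^{1-a}$ for some $a>0$. Predictions for the Sherrington--Kirkpatrick model suggest that the true order may be $n^{1/3}$.

Theorem \ref{thm:main} provides paths, but does not show that a random walk finds them. Does the Metropolis chain for MAXCUT, at any fixed temperature and from a typical equilibrium state, equilibrate in time $e^{o(n)}$?

The splitting of a vertex into two equal halves in Lemma \ref{lem:even} is also available in regular graphs of even degree. We conjecture that Theorem \ref{thm:main} holds for random $d$-regular graphs for every $d\ge3$. For MAX $k$-CUT with $k\ge3$ the argument breaks down, since no analogue of the flip $x\mapsto\bar x$ turns the constraint that two halves agree into a PSD kernel. For large $k$, colorings are known to shatter \cite{AC}. We do not know whether, for $k=3$ and large $c$, the nearly optimal partitions form a single cluster.

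\end{document}
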